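# $k$-Servers with Spares: Beating $\log^2$ on Every Metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $(h,k)$-server problem, in which $k$ online servers compete against $h$ offline servers. For $k=h$, the randomized competitive ratio on general metrics is $\Theta(\log^2 h)$. We show that any constant fraction of spare servers breaks this barrier: the ratio drops to $O(\log^{3/2}h)$ on every finite metric. The main tool is an explicit online reduction from general metrics to HSTs. It loses a factor $O(\log h)$, whatever the size and aspect ratio of the metric.

## 1 Introduction

In the $k$-server problem, $k$ servers occupy points of a metric space $(X,d)$. Requests $r_1,r_2,\ldots\in X$ arrive one at a time, and a server must visit each before the next is revealed. The cost is the total distance traveled. In the $(h,k)$-server problem, this cost is compared with the best offline solution using $h\le k$ servers. We write $\varepsilon:=(k-h)/k$ for the fraction of spare servers.

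The case $h=k$ is now well understood. The deterministic ratio is $k$ [MMS90, KP95, CKZ26]. For randomized algorithms, Bansal et al. [BBMN15] obtained $\operatorname{polylog}(k,|X|)$, and Bubeck et al. [BCLLM18] obtained $O(\log^2k)$ on hierarchically separated trees (HSTs). Lee [Lee18] proposed a dynamic embedding to carry such bounds to all metrics, but withdrew the claim after a gap was found. Bubeck, Coester and Rabani [BCR23] proved a lower bound of $\Omega(\log^2k)$, and a recent preprint of OpenAI [OAI26] matches it on every metric.

Much less is known about spare servers. For constant $\varepsilon$ they make paging $O(1)$-competitive [ST85]. The projection algorithm of Buchbinder, Gupta, Molinaro and Naor [BGMN19] has ratio $O(\min\{D,\log k\}\log(1/\varepsilon))$ on depth-$D$ HSTs. On general metrics, to our knowledge, the best bound in terms of $h$ has been $O(\log^2h)$, obtained by leaving the spare servers unused. Our main result is that they help on every metric.

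**Theorem 1.1 (General Metrics).** *For every finite metric space and all $k>h\ge2$, there is a randomized algorithm for the $(h,k)$-server problem with competitive ratio $O(\log^{3/2}h\cdot\log(2/\varepsilon))$.*

The theorem has two ingredients. The first does not need spare servers.

**Theorem 1.2 (Reduction to HSTs).** *Fix $h\ge2$ and a finite metric of diameter $\Delta$. There is a randomized online procedure that maps each request $r_t$ to a leaf $\hat r_t$ of an HST of diameter $O(\Delta)$, with the following properties.*

*(a) For every request sequence, the optimal $h$-server cost of $\hat r_1,\hat r_2,\ldots$ has expectation $O(\log h)\cdot(OPT+h\Delta)$.*

*(b) For every $k$, any way of serving $\hat r_1,\hat r_2,\ldots$ with $k$ servers starting at the root can be converted online into a way of serving $r_1,r_2,\ldots$. The new cost is at most $17$ times the old cost, plus $k\Delta$.*

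**Theorem 1.3 (HSTs).** *For $k>h\ge2$, there is a randomized $(h,k)$-server algorithm on HSTs with competitive ratio $O(\sqrt{\log h}\cdot\log(2/\varepsilon))$. Its additive constant depends only on $k$ and the diameter.*

Running the second on the output of the first proves Theorem 1.1. On tree metrics, including the line, the randomness can be removed.

**Corollary 1.4.** *On every finite weighted tree, for $k\ge h+2$, there is a deterministic algorithm with competitive ratio $O(\varepsilon^{-1}\log^{3/2}h\cdot\log(2/\varepsilon))$.*

We do not show that the exponent $3/2$ is optimal. Also, Theorem 1.1 improves on [OAI26] only when $\log(1/\varepsilon)=o(\sqrt{\log h})$.

**Techniques.** The HST algorithm puts random prices on the edges, solves the offline problem under these prices, and plays the average solution. This average is the gradient of the optimal value, so integration by parts expresses its movement. Only $O(\log h)$ edges matter for each request. Their contributions are independent with mean zero, so they add up to $O(\sqrt{\log h})$. The argument needs each request to affect a noticeable fraction of the price vectors. The spare servers provide this: we stop working on a request once it is covered with probability $1-\varepsilon$.

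The embedding uses random ball partitions whose centers are sampled from a probability measure, the *guide*. The guide keeps mass $1/\operatorname{poly}(h)$ at the current request, which replaces the usual $\log|X|$ by $\log h$. The centers are particles that move with the guide and keep their names. A tight group of servers can therefore drift a long way without changing cells at large scales. Where the guide's mass grows quickly with the radius, a light and fast particle could relabel many servers at once. There we sample centers from stationary *footprints* of the guide instead.

**Roadmap.** We begin in §2 with HSTs, the shorter half of the argument. In §3 we define the guide and bound its activity by $OPT$. In §4 we build the embedding. Two calculations and the proof of Corollary 1.4 are in the appendix.

### 1.1 Related Work

Bienkowski et al. [BBCJ20] proved a lower bound of $\Omega(\log\log h)$ that holds for all $k$. Deterministic algorithms for bounded-depth trees appear in [BEJK19].

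The closest work to Theorem 1.2 is [OAI26]. It also builds a tree of label strings with moving representatives, and it shields concentrated mass from cell boundaries, an idea from [Lee18]. Its partitions are driven by the posterior of an optimal solution under a known input distribution. Its realization step uses a tree allocation that is dominated by that posterior. Our embedding depends only on the requests and accepts any solution on the tree.

We borrow several other ideas. The ball partitions are those of [CKR05, FRT04], and telescoping of mass ratios appears in [FRT04, KLMN05, OAI26]. The guide is a biased form of the Harmonic algorithm [RS94]. Section 2 adapts the perturbed leader [KV05] and Sellke's functional Steiner point [Sel20], where concentration also gives a square-root saving. Lemma 2.1 is a form of the quasiconvexity of [KP95], and the potential in §2.3 is from [BCLLM18, BGMN19]. Rounding with hysteresis on trees is used in [CC26].

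### 1.2 Notation and Preliminaries

Logarithms are natural, $B(y,s)$ is a closed ball, and $A\lesssim B$ means $A\le CB$ for an absolute constant $C$. The adversary is oblivious. Additive constants may depend on $X$ and $k$. We write $OPT$ for the optimal $h$-server cost, and assume that the optimum moves a server only to serve the current request.

An *HST* is a rooted tree with all leaves at the same depth. The edge above a node $u$ has length $w_u$, which depends only on the depth and drops by a factor $16$ per level. Requests are at leaves. For a measure $x$ on the nodes, $x(u)$ is the mass in the subtree of $u$. Our trees are countable and are revealed online. This is harmless, since nodes that never carry mass play no role.

We use one outside result, the rounding theorem of [BBMN15, §5.2]. It applies to HSTs whose lengths drop by a factor greater than $5$. *An online fractional solution with leaf masses in $[0,1]$, total mass $k$, and mass $1$ at each request can be rounded online to a randomized $k$-server solution, losing a constant factor in cost.*

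Our solutions may have total mass below $k$, mass at the root, or more than $1$ at a leaf. To apply the theorem, put unit masses on $k$ dummy leaves in a new branch. Then follow the given solution lazily, moving mass only into the requested leaf and only until it holds $1$. By the triangle inequality this adds $O(k)$ times the diameter to the cost.

## 2 The $(h,k)$-Server Problem on HSTs

Let $\eta:=\min\{\varepsilon,1/2\}$. We maintain a measure $x^t$ of mass $h$ with $x^t(r_t)\ge1-\eta$. The measure $x^t/(1-\eta)$ has mass at most $k$ and serves the request. So for Theorem 1.3 it suffices to bound the movement of $x^t$.

### 2.1 The Perturbation Algorithm

Let $p$ be the smallest even integer with $p\ge\log(1/\eta)$. For each non-root node $u$, let $\xi_u$ be independent with density proportional to $(1-\xi^2)^{2p}$ on $[-1,1]$. The *price* of a node is the sum of $w_u\xi_u$ along its path from the root. Prices are $1$-Lipschitz.

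Request $t$ receives a *penalty* $c_t\ge0$ that does not depend on $\xi$. A *schedule* for the first $t$ requests assigns disjoint subsequences of them to $h$ servers starting at the root. It pays the distance traveled, the penalties of unassigned requests, and the price of each server's final position. Let $W_t(\xi)$ be the least cost of a schedule.

This is a minimum of finitely many affine functions of $\xi$. For almost every $\xi$, all optimal schedules end in the same configuration $Y_t$, and $\partial W_t/\partial\xi_u=w_uY_t(u)$. The algorithm plays
$$x^t:=\mathbb E[Y_t].$$

It remains to choose the penalty. Let $W_{t-1}+Z_t$ be the least cost of a schedule that serves request $t$. Since prices are $1$-Lipschitz, $Z_t\ge0$. Set
$$c_t:=\min\{c\ge0:\Pr[Z_t>c]\le\eta\},\qquad D_t:=W_t-W_{t-1}=\min\{Z_t,c_t\}.$$
If $Z_t\le c_t$, some optimal schedule ends with a server at $r_t$. Hence $x^t(r_t)\ge1-\eta$. Also $0\le D_t\le c_t$ and $\mathbb E D_t\ge\eta c_t$. The optimal solution is a schedule without penalties, so $\sum_t\mathbb ED_t$ is at most $OPT$ plus $h$ times the diameter.

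### 2.2 Properties of the Perturbed Optimum

**Lemma 2.1 (One Swap).** *For almost every $\xi$, either $Y_t=Y_{t-1}$, or $Y_t$ arises from $Y_{t-1}$ by moving one server to $r_t$.*

*Proof.* Schedules are integral flows of value $h$ in the following network. Request $i$ is an arc of capacity $1$ and cost $-c_i$. The source and the head of each request arc connect to the tails of all later request arcs, at cost equal to the distance. They also connect to the sink, at cost equal to their price.

An optimal flow for $t-1$ requests is optimal among flows that avoid arc $t$. If it is not optimal for $t$ requests, augmenting along one simple cycle through arc $t$ makes it so. This cycle continues from arc $t$ to the sink, and leaves the sink exactly once. So it replaces one final position by $r_t$. ∎

Let $f(u):=x^t(u)-x^{t-1}(u)$. On the path from the root to $r_t$, the lemma shows that $f(u)\in[0,1]$ is the probability that the swap enters the subtree of $u$.

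**Lemma 2.2 (Square-Root Bound).** *For any set $A$ of non-root nodes chosen independently of $\xi$,*
$$\sum_{u\in A}w_uf(u)\lesssim p\sqrt{|A|}\cdot\mathbb ED_t.$$

*Proof.* Let $S(\xi):=4p\xi/(1-\xi^2)$ be minus the logarithmic derivative of the density. The function $D_t$ is Lipschitz and the density vanishes at $\pm1$. Integration by parts gives
$$w_uf(u)=\mathbb E[\partial D_t/\partial\xi_u]=\mathbb E[D_t\,S(\xi_u)].$$
Let $1/p+1/q=1$. Then $\|D_t\|_q\le c_t^{1/p}(\mathbb ED_t)^{1/q}\le\eta^{-1/p}\,\mathbb ED_t\le e\,\mathbb ED_t$. In §A.1 we check that $\|\sum_{u\in A}S(\xi_u)\|_p\lesssim p\sqrt{|A|}$. Hölder's inequality completes the proof. ∎

### 2.3 Bounding the Movement

Write $\bar u$ for the parent of $u$, and let $\Psi(x):=\sum_uw_u\big(x(u)-\tfrac23x(\bar u)\big)^+$. This is at most $h$ times the diameter. Call $u$ *heavy* if $x^{t-1}(u)>\frac23x^{t-1}(\bar u)$, and *light* otherwise. Each node has at most one heavy child. The linear function
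$$\Psi_0(x):=\sum_{u\text{ heavy}}w_u\big(x(u)-\tfrac23x(\bar u)\big)$$
is at most $\Psi$ everywhere and equals it at $x^{t-1}$.

Consider a swap whose descent to $r_t$ starts with the edge above $u$. Its length is at most $2.2w_u$. At each depth below $u$, at most two terms of $\Psi_0$ change, each by at most $2/3$ of its weight. These changes total at most $0.1w_u$. So $\Psi_0$ rises by at least $0.9w_u$ if $u$ is heavy, and falls by at most $1.1w_u$ if $u$ is light. Taking expectations, the movement in step $t$ is at most
$$3\big(\Psi(x^t)-\Psi(x^{t-1})\big)+6\sum_{u\text{ light, on the path to }r_t}w_uf(u).$$

Let $a$ be the highest node on this path with $x^{t-1}(a)\le1/10$, if there is one. Then $f(a)\ge0.4$. So the nodes at or below $a$ contribute at most $\frac{16}{15}w_a\le3w_af(a)$ to the sum. At most $\log_{3/2}(10h)$ other nodes on the path are light. Apply Lemma 2.2 to these nodes together with $a$, and sum over $t$. The total movement is $O(p\sqrt{\log h})\cdot OPT$ plus a constant. This proves Theorem 1.3.

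## 3 The Guide

We return to a general metric. The guide is a probability measure $\nu$ on $X$, initially a point mass. Fix
$$\gamma:=\tfrac1{4000},\qquad\delta:=\tfrac12(2000h)^{-1/\gamma},\qquad L:=\log(2/\delta)=O(\log h).$$
With $\kappa(x):=\min\{1,x^{-2}\}$, define the *smoothed mass*
$$M(y,s):=\delta+\sum_z\nu(z)\,\kappa\big(d(y,z)/s\big),\qquad M(y,0):=\delta+\nu(y).$$
It lies in $[\delta,2]$ and is at least $\nu(B(y,s))$. Comparing term by term, for $\lambda\ge1$,
$$M(y,s)\le M(y,\lambda s)\le\lambda^2M(y,s),\qquad M(y',s)\le M\big(y,s+d(y,y')\big).\tag{1}$$

We often use the following *shift bound*. If $F$ is nondecreasing and its values lie in an interval of length $L$, then $\int(F(s+x)-F(s))\,ds\le xL$. With (1), it gives
$$\int_0^\infty|\log M(y,s)-\log M(y',s)|\,ds\le2L\,d(y,y').\tag{2}$$

### 3.1 The Dynamics

When a request arrives at $r$, write $d_z:=d(z,r)$ and set
$$v(s):=M(r,s)^{-\gamma},\qquad\varphi(s):=v(s)/s.$$
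The guide runs in continuous time. *While $\nu(r)<\delta$, mass flows from each $z\ne r$ to $r$ at rate $J(z):=\varphi(d_z)\nu(z)$.* This stops in finite time. Both $v$ and $\varphi$ are nonincreasing in $s$. For $\lambda\ge1$, (1) gives $v(s/\lambda)\le\lambda v(s)$ and $\varphi(s/\lambda)\le\lambda^2\varphi(s)$.

Whenever a point $y$ and a radius $s$ are under discussion, we write $\rho:=d(y,r)$ and $R:=\max\{\rho,s\}$. We have
$$\partial_tM(y,s)=\sum_zJ(z)\big[\kappa(\rho/s)-\kappa(d(y,z)/s)\big]=g(y,s)-\ell(y,s),$$
where $g$ collects the positive terms and $-\ell$ the negative ones. Define the *gain*, *loss* and *activity* of $y$ by
$$G(y):=\int_0^\infty\frac{g(y,s)}{M(y,s)}ds,\qquad\Lambda(y):=\int_0^\infty\frac{\ell(y,s)}{M(y,s)}ds,\qquad a(y):=G(y)+\Lambda(y)+v(\rho).$$

**Lemma 3.1 (Losses).**

*(a) $\ell(y,s)\le68\,\varphi(R)M(y,s)$, and $\ell(y,s)=0$ for $s\ge\rho$. Hence $\Lambda(y)\le68\,v(\rho)$.*

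*(b) $\sum_{z\in B(y,6s)}J(z)\min\{d_z,s\}\lesssim s\,\varphi(R)M(y,s)$.*

*Proof.* We first show that
$$\sum_zv(d_z)\,\kappa(d(y,z)/s)\,\nu(z)\le34\,v(R)M(y,s).\tag{3}$$
Points with $d_z\ge R/2$ contribute at most $2v(R)M(y,s)$. The other points have $\kappa(d(y,z)/s)\le4\kappa(\rho/s)$. Since $M(r,d_z)\ge\nu(B(r,d_z))$,
$$\sum_{d_z\le R}v(d_z)\nu(z)\le\int_0^{\nu(B(r,R))}x^{-\gamma}dx\le2v(R)M(r,R).$$
Finally, $\kappa(\rho/s)M(r,R)\le4(s/R)^2M(y,R)\le4M(y,s)$ by (1). This proves (3).

For (a), a negative term requires $d(y,z)<\rho$ and $s<\rho$. In that case
$$\kappa(d(y,z)/s)-\kappa(\rho/s)\le\kappa(d(y,z)/s)\big(1-d(y,z)^2/\rho^2\big)\le\kappa(d(y,z)/s)\cdot2d_z/\rho.$$
Multiply by $J(z)$ and apply (3).

For (b), if $\rho\le12s$, apply (3) with $\kappa\ge1/36$ on the ball and $v(R)\le12s\varphi(R)$. Otherwise $d_z\ge\rho/2$ on the ball, so $J(z)\le4\varphi(R)\nu(z)$. The ball has mass at most $36M(y,s)$. ∎

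**Lemma 3.2 (Gains).** $v(\rho)\le3+24\gamma\,G(y)$.

*Proof.* Let $J_{>s}:=\sum_{d_z>s}J(z)$. We have $\partial_sM(r,s)=\sum_{d_z>s}2s\,\nu(z)/d_z^2$, and $v(s)\le(d_z/s)v(d_z)$ for each term of this sum. Hence $-v'(s)\le2\gamma J_{>s}/M(r,s)$. Since $v\le1$ for large $s$,
$$v(3\rho)\le1+6\gamma\int_\rho^\infty\frac{J_{>3s}}{M(r,3s)}\,ds.$$
Let $s\ge\rho$. A point with $d_z>3s$ has $d(y,z)>2s$, so $g(y,s)\ge\frac34J_{>3s}$. Also $M(y,s)\le M(r,3s)$. Thus $v(3\rho)\le1+8\gamma G(y)$, and $v(\rho)\le3v(3\rho)$. ∎

### 3.2 The Potential Function

**Lemma 3.3 (Total Activity).** *While the guide processes a request, let $y_1,\ldots,y_h$ be the positions of the optimal servers before they serve it. Over the whole sequence,*
$$\int\sum_ia(y_i)\,dt\lesssim L\,(OPT+h\Delta).$$

*Proof.* Let
$$\Phi(y):=\int_0^\infty\log\frac{1+\delta}{M(y,s)}\,ds\in[0,L\Delta].$$
The potential is the sum of $\Phi$ over $2h$ points: the optimal servers before serving the current request, and the same servers after serving it.

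*When OPT moves.* These points travel at most $2\,OPT$ in total. By (2), the potential rises by at most $4L\cdot OPT$.

*When the guide moves.* We have $\partial_t\Phi(y)=\Lambda(y)-G(y)$. Lemmas 3.1 and 3.2 give $\Lambda(y)\le204+G(y)/2$. One of the $2h$ points is $r$ itself. Since $\nu(r)\le\delta$, we have $v(0)\ge2000h$, and Lemma 3.2 gives $G(r)\ge2000h-3$. So the potential falls at rate at least
$$\tfrac12\sum G-408h\ge\tfrac14\sum G+h.$$
The same two lemmas give $a(y)\lesssim G(y)+1$, and the claim follows. ∎

### 3.3 Footprints

For each $\sigma\in\{2^j:j\in\mathbb Z\}$ we keep a measure $\mu_\sigma$, initially equal to $\nu$. Let
$$\varphi_\sigma(z):=\varphi(\max\{d_z,\sigma\}),\qquad F_\sigma:=\sum_zJ(z)\min\{1,d_z/\sigma\},\qquad K:=16\cdot69.$$
While the guide runs,
$$\partial_t\mu_\sigma(z)=K\varphi_\sigma(z)\big(\nu(z)-\mu_\sigma(z)\big)+F_\sigma\mathbf 1_{z=r}.\tag{4}$$
So $\mu_\sigma$ records where the guide has recently been. Unlike $\nu$, it decays at nearly the same rate throughout any ball of radius $O(\sigma)$. Specifically, for $z\in B(y,3\sigma)$, the quantities $\max\{d_z,\sigma\}$ and $\max\{\rho,\sigma\}$ are within a factor $4$. Hence
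$$\varphi_\sigma(z)\text{ is within a factor }16\text{ of }\varphi(\max\{\rho,\sigma\}).\tag{5}$$

**Lemma 3.4 (Footprints).** *There is a constant $C_0$ such that at all times, for all $y$ and $\sigma$:*

*(a) $\mu_\sigma\le4\mu_{2\sigma}$ pointwise;*

*(b) $\mu_\sigma(B(y,3\sigma))\le C_0M(y,\sigma)$;*

*(c) $\mu_\sigma(B(y,\sigma/2))\ge\nu(B(y,\sigma/4))/512$.*

We defer the proof to §A.2.

## 4 The Embedding

### 4.1 Labels and Addresses

We make the following independent random choices.

- An infinite sequence of *particles*, all starting at the guide's initial point. While the guide runs, a particle at $z$ jumps to $r$ at rate $\varphi(d_z)$. At every time their positions are i.i.d. with law $\nu$.
- An infinite sequence of *marks* $(z_i,e_i)$, uniform in $X\times[0,2C_0]$.
- A threshold $\zeta$ uniform in $[0.3,0.6]$, and shifts $\alpha,\beta$ uniform in $[0,1]$.

For $s>0$, let $\sigma$ be the power of two with $\sigma\le s<2\sigma$. Put
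$$m(y,s):=\mu_\sigma(B(y,s)),\qquad\chi(y,s):=\log\frac{M(y,s)}{M(y,s/16)}\in[0,\log256].$$
The *label* of $y$ at scale $s$ is defined in one of two modes.

- If $\chi(y,s)\le\zeta$, it is the name of the first particle in $B(y,s)$.
- Otherwise, it is the name of the first mark with $z_i\in B(y,s)$ and $e_i\le\mu_\sigma(z_i)$.

A point that has been requested keeps positive $\nu$-mass. So by Lemma 3.4(c), its labels exist almost surely. The *epoch* of a particle at scale $s$ is $\lfloor\alpha+\lambda/s\rfloor$, where $\lambda$ is the distance it has traveled so far.

Let $d_{\min}$ be the smallest positive distance. The *scales* are the numbers $16^{j+\beta}$, $j\in\mathbb Z$, that lie in $[d_{\min}/16,16\Delta)$. The *address* of $y$ lists its labels from the largest scale to the smallest, followed by $y$ itself. A particle label also *shows* its epoch at that scale, unless the preceding label is the same particle.

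The HST is the prefix tree of all possible addresses. The edge above a node at scale $s$ has length $s$, and leaf edges are $16$ times shorter than the smallest scale. We let $\hat r_t$ be the address of $r_t$ once the guide has processed $r_t$.

Two addresses that first differ at scale $s$ are at distance $O(s)$. Moreover, the random shift $\beta$ gives
$$\mathbb E\sum_{\text{scales }s}s\,F(s)\le\int_0^\infty F(s)\,ds\qquad\text{for every }F\ge0.\tag{6}$$

### 4.2 From the Tree Back to the Metric

*Proof of Theorem 1.2(b).* When a tree server serves $\hat r_t$, move the corresponding real server to $r_t$. The first moves cost at most $k\Delta$.

Suppose a server serves requests $t<t'$ consecutively. If their leaves coincide, then $r_t=r_{t'}$. If the leaves meet only at the root, their tree distance is at least $\Delta$. Otherwise their lowest common ancestor is at some scale $s$, and their tree distance is at least $s/8$. If the label of this ancestor is a mark, then $d(r_t,r_{t'})\le2s$. If it is a particle, then $d(r_t,r_{t'})$ is at most $2s$ plus the distance the particle traveled between the two requests.

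Charge this travel to the ancestor $u$ at the top of the run of consecutive labels equal to that particle. The node $u$ shows an epoch, and both requests occur during it. For a fixed server, the charges to $u$ come from disjoint time intervals within this epoch. They therefore total at most $w_u$, which the server paid to enter the subtree of $u$. ∎

### 4.3 A Second Potential

The particle mode is used only where the ball holds a good share of the smoothed mass.

**Lemma 4.1.** *If $\chi(y,s)\le0.6$, then $\delta+\nu(B(y,s/8))\ge M(y,s)/4$. If also $M(y,s/16)\ge7\delta/4$, then*
$$\nu(B(y,s/8))\ge M(y,s/16)/14\ge M(y,s)/28.$$

*Proof.* A point outside $B(y,s/8)$ contributes at most a quarter as much to $M(y,s/16)$ as to $M(y,s)$. Hence
$$M(y,s/16)\le\delta+\nu(B(y,s/8))+\tfrac14(M(y,s)-\delta).$$
Since $M(y,s)\le2M(y,s/16)$, we get $\nu(B(y,s/8))\ge\frac12M(y,s/16)-\frac34\delta$. Both claims follow. ∎

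Let $\theta(y,s)$ equal $0$ when $\chi(y,s)\le0.15$ and $1$ when $\chi(y,s)\ge0.3$, and be linear in $\chi$ in between. Then $\theta\lesssim\chi$, and the mark mode can occur only when $\theta=1$. Define
$$\psi(y,s):=\log\frac{(C_0+1)M(y,s)}{\delta+m(y,s)},\qquad\Theta(y):=\int_0^\infty\theta(y,s)\,\psi(y,s)\,ds.$$
By Lemma 3.4(b), $0\le\psi\lesssim L$. Since $\theta=0$ for $s\ge16\Delta$, we have $0\le\Theta\lesssim L\Delta$. By Lemmas 4.1 and 3.4(c),
$$\psi(y,s)\lesssim1\quad\text{whenever }\theta(y,s)<1.\tag{7}$$

### 4.4 When OPT Moves

**Lemma 4.2.** *Suppose $\nu(r)\ge\delta$ and $y$ has been requested before. The expected tree distance between the current addresses of $y$ and $r$ is $O(L\,d(y,r))$. Also $|\Theta(y)-\Theta(r)|\lesssim L\,d(y,r)$.*

*Proof.* Assume $\rho=d(y,r)>0$. If all labels down to some scale agree, so do the epochs shown. By (6), the expected distance is therefore $O(\rho+\int P_s\,ds)$, where $P_s$ is the probability that the labels at scale $s$ differ. Radii $s\le64\rho$ contribute $O(L\rho)$ to both claims. So assume $s>64\rho$, and hence $\sigma>32\rho$.

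Call $\sigma$ *active* if $M(r,4\sigma)\ge e^{0.15}M(r,\sigma/32)$. By telescoping, $O(L)$ values of $\sigma$ are active. If $\sigma$ is inactive, then (1) gives $\theta(y,s)=\theta(r,s)=0$. Put
$$Q_s:=\mathbf 1_{\sigma\text{ active}}\cdot\log\frac{\mu_\sigma(B(r,s+\rho))}{\mu_\sigma(B(r,s-\rho))}.$$
Both $B(y,s)$ and $B(r,s)$ lie between $B(r,s-\rho)$ and $B(r,s+\rho)$. If the labels differ, then either the modes differ, or the first particle or eligible mark in the outer ball misses the inner ball. Thus
$$P_s\lesssim|\chi(y,s)-\chi(r,s)|+\log\frac{\nu(B(r,s+\rho))}{\nu(B(r,s-\rho))}+Q_s.$$
Applying (7) at the point with the smaller $\theta$, we also get
$$|(\theta\psi)(y,s)-(\theta\psi)(r,s)|\lesssim|\chi(y,s)-\chi(r,s)|+|\log M(y,s)-\log M(r,s)|+Q_s.$$
By (2) and the shift bound, every term other than $Q_s$ integrates to $O(L\rho)$. The shift bound on each interval $[\sigma,2\sigma)$ gives
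$$\int Q_s\,ds\le2\rho\sum_{\sigma\text{ active}}\log\frac{\mu_\sigma(B(r,3\sigma))}{\mu_\sigma(B(r,\sigma/2))}.$$

It remains to show that this sum is $O(L)$. Let $H(\sigma):=\log\mu_\sigma(B(r,\sigma/2))$. We use three facts.

- By Lemma 3.4(a), $H(2\sigma)\ge H(\sigma)-O(1)$, and each summand is at most $H(8\sigma)-H(\sigma)+O(1)$.
- By Lemma 3.4(b), $H(\sigma)\le\log M(r,\sigma)+O(1)$.
- If $\sigma$ is inactive, then $H(\sigma)\ge\log M(r,\sigma)-O(1)$. This follows from Lemmas 4.1 and 3.4(c), since $M(r,\cdot)\ge2\delta$.

Take a maximal run $\sigma_1<\cdots<\sigma_n$ of consecutive active values, and let $\sigma_0:=\sigma_1/2$, which is inactive. The sum over the run telescopes to at most
$$3\log\frac{M(r,\sigma_n)}{M(r,\sigma_0)}+O(n).$$
Adding over all runs gives $O(L)$. ∎

### 4.5 When OPT Waits

**Lemma 4.3.** *There is a constant $C_1$ with the following property. If $\nu(y)\ge\delta$ at time $t_0$, then the expected tree distance between the addresses of $y$ at times $t_0$ and $t_1\ge t_0$ is at most*
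$$C_1\big(\Theta_{t_0}(y)-\Theta_{t_1}(y)\big)+O\Big(\int_{t_0}^{t_1}a(y)\,dt\Big).$$

*Proof.* Let $E_s$ be the event that, during $[t_0,t_1]$, the label of $y$ at scale $s$ changes or an epoch shown there changes. By (6), it suffices to bound $\int\Pr[E_s]\,ds$.

Fix $s$, and drop the arguments $(y,s)$. By (4) and (5), $\partial_tm=b-b'$, where the *births* $b$ and *deaths* $b'$ are nonnegative and $b'\lesssim\varphi(R)\,m$.

Let $\tau$ be the first time at which $M(y,s/16)=7\delta/4$ or $m=\delta/8192$. This time is deterministic. At $t_0$ we have $M(y,s/16)\ge2\delta$ and $m\ge\delta/512$. Before $\tau$, whenever $\chi\le0.6$, Lemmas 4.1 and 3.4(c) give
$$\nu(B(y,s))\ge M/28,\qquad m\ge\delta/4096.\tag{8}$$
Before $\tau$, four kinds of change can occur. We bound their expected rates.

*Changes of mode.* Since $\zeta$ is uniform, the rate is $O(|\partial_t\chi|)$.

*Changes of the first particle.* Let $I$ be the sum of $J(z)$ over those $z$ for which exactly one of $z,r$ lies in $B(y,s)$. The first particle leaves the ball, or an earlier one enters, at rate $I/\nu(B(y,s))$. In the particle mode this is $O(I/M)$ by (8).

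*Changes of the first mark.* Likewise, the rate is at most
$$\theta\cdot\frac{b+b'}m\lesssim\frac{\theta b}{\delta+m}+\chi\,\varphi(R).$$

*Changes of a shown epoch.* In the particle mode, the label sits at $z\in B(y,s)$ with probability $O(\nu(z)/M)$. Its jump changes the epoch with probability at most $\min\{1,d_z/s\}$, because $\alpha$ is uniform. By Lemma 3.1(b), its epoch changes at rate $O(\varphi(R))$.

The epoch is shown in only three cases:

- $s$ is the largest scale;
- scale $16s$ is in the mark mode, which has probability $O(\chi(y,16s))$;
- scale $16s$ is in the particle mode, and its first particle lies outside $B(y,s)$.

In the last case, Lemma 4.1 gives $\nu(B(y,16s))\gtrsim M(y,16s)$. The mass of $B(y,16s)\setminus B(y,s)$ is $O(M(y,16s)-M(y,s/16))$. So this case has probability $O(\chi(y,s)+\chi(y,16s))$. All three cases are independent of the position of the first particle in $B(y,s)$. The rate is therefore $O(\omega\,\varphi(R))$, where
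$$\omega:=\chi(y,s)+\chi(y,16s)+\mathbf 1_{\Delta\le s<16\Delta}.$$

Combining the four kinds, if $\tau>t_1$ then
$$\Pr[E_s]\lesssim\int_{t_0}^{t_1}\Big(|\partial_t\log M|+|\partial_t\log M(y,s/16)|+\frac IM+\omega\,\varphi(R)+\frac{\theta b}{\delta+m}\Big)dt.\tag{9}$$
This also holds if $\tau\le t_1$, because the integral is then $\Omega(1)$. Indeed, one possibility is that $M(y,s/16)$ fell by a factor $8/7$. The other, by (8), is that $m$ halved during a period in which $\chi>0.6$. Since $\partial_t\log m\ge-O(\varphi(R))$, the term $\omega\varphi(R)$ then integrates to $\Omega(1)$.

We now integrate (9) over $s$. The first two terms give $O(G(y)+\Lambda(y))$ by definition.

For the third term, fix $z$, and let $x_1\le x_2$ be the two distances $\rho$ and $d(y,z)$. The contribution of $z$ to $G(y)+\Lambda(y)$ is
$$J(z)\int_{x_1}^{x_2}\!\int_0^x\frac{2s^2}{x^3M(y,s)}\,ds\,dx\ \ge\ \frac23J(z)\int_{x_1}^{x_2}\frac{dx}{M(y,x)}.$$
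Hence $\int(I/M)\,ds\le\frac32(G(y)+\Lambda(y))$.

For the fourth term, we claim that $\int\omega\,\varphi(R)\,ds\lesssim v(\rho)$. The radii $s\le\rho$ contribute $O(\rho\varphi(\rho))=O(v(\rho))$, and the indicator also contributes $O(v(\rho))$. For $s>\rho$ we have $v(s)\lesssim M(y,s)^{-\gamma}$. Using $\gamma\chi\le e^{\gamma\chi}-1$,
$$\int_\rho^\infty\chi(y,s)\,v(s)\frac{ds}s\lesssim\int_\rho^\infty\big(M(y,s/16)^{-\gamma}-M(y,s)^{-\gamma}\big)\frac{ds}s\lesssim M(y,\rho/16)^{-\gamma}\lesssim v(\rho).$$
The term $\chi(y,16s)$ reduces to this one by rescaling $s$.

For the last term, differentiate $\theta\psi$ to get
$$\frac{\theta b}{\delta+m}=-\partial_t(\theta\psi)+\psi\,\partial_t\theta+\theta\,\partial_t\log M+\frac{\theta b'}{\delta+m}.$$
By (7), $\psi\,\partial_t\theta=O(|\partial_t\chi|)$ at almost all times. So the final three summands are bounded by terms already treated. The first summand integrates to $\Theta_{t_0}(y)-\Theta_{t_1}(y)$. ∎

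### 4.6 Wrapping Up

*Proof of Theorem 1.2(a).* Serve $\hat r_t$ with the server that the optimum uses for $r_t$. Each server's first move costs $O(\Delta)$.

Suppose a server serves $y$ and then $r$. Let $t_0$ and $t_1$ be the times at which the guide finishes these two requests. Route the server through the address of $y$ at time $t_1$. By Lemmas 4.3 and 4.2, its expected cost is at most
$$C_1\big(\Theta_{t_0}(y)-\Theta_{t_1}(r)\big)+O\Big(L\,d(y,r)+\int_{t_0}^{t_1}a(y)\,dt\Big).$$
For each server the $\Theta$ terms telescope to $O(L\Delta)$. The distances sum to at most $OPT$, and Lemma 3.3 bounds the activity. The total is $O(L)\cdot(OPT+h\Delta)$. ∎

The embedding does not depend on the choices of the tree algorithm, so the leaves $\hat r_t$ form an oblivious input for it. Theorems 1.2 and 1.3 therefore give Theorem 1.1.

## References

[BBCJ20] M. Bienkowski, J. Byrka, C. Coester, Ł. Jeż. Unbounded lower bound for $k$-server against weak adversaries. STOC 2020.

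[BBMN15] N. Bansal, N. Buchbinder, A. Mądry, J. Naor. A polylogarithmic-competitive algorithm for the $k$-server problem. J. ACM, 2015.

[BCLLM18] S. Bubeck, M. B. Cohen, J. R. Lee, Y. T. Lee, A. Mądry. $k$-server via multiscale entropic regularization. STOC 2018.

[BCR23] S. Bubeck, C. Coester, Y. Rabani. The randomized $k$-server conjecture is false! STOC 2023.

[BEJK19] N. Bansal, M. Eliáš, Ł. Jeż, G. Koumoutsos. The $(h,k)$-server problem on bounded depth trees. ACM Trans. Algorithms, 2019.

[BGMN19] N. Buchbinder, A. Gupta, M. Molinaro, J. Naor. $k$-servers with a smile: online algorithms via projections. SODA 2019.

[CC26] C. Coester, R. Cosson. Randomized $k$-server in polynomial time. ICALP 2026.

[CKR05] G. Calinescu, H. Karloff, Y. Rabani. Approximation algorithms for the 0-extension problem. SIAM J. Comput., 2005.

[CKZ26] C. Coester, E. Koutsoupias, M. Zbysiński. The $k$-server conjecture is true. arXiv:2609.15979.

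[FRT04] J. Fakcharoenphol, S. Rao, K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. JCSS, 2004.

[KLMN05] R. Krauthgamer, J. R. Lee, M. Mendel, A. Naor. Measured descent: a new embedding method for finite metrics. GAFA, 2005.

[KP95] E. Koutsoupias, C. Papadimitriou. On the $k$-server conjecture. J. ACM, 1995.

[KV05] A. Kalai, S. Vempala. Efficient algorithms for online decision problems. JCSS, 2005.

[Lee18] J. R. Lee. Fusible HSTs and the randomized $k$-server conjecture. arXiv:1711.01789.

[MMS90] M. Manasse, L. McGeoch, D. Sleator. Competitive algorithms for server problems. J. Algorithms, 1990.

[OAI26] OpenAI. Squared-logarithmic randomized $k$-server on arbitrary metrics. Preprint, github.com/openai/math, September 2026.

[RS94] P. Raghavan, M. Snir. Memory versus randomization in on-line algorithms. IBM J. Res. Dev., 1994.

[Sel20] M. Sellke. Chasing convex bodies optimally. SODA 2020.

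[ST85] D. Sleator, R. Tarjan. Amortized efficiency of list update and paging rules. Commun. ACM, 1985.

## A Omitted Proofs

### A.1 The Moment Bound in Lemma 2.2

Let $1\le j\le p/2$. We have $(1-\xi^2)^{2p-2j}\le e^{-p\xi^2}$ and $\int_{-1}^1(1-\xi^2)^{2p}d\xi\gtrsim p^{-1/2}$. Hence
$$\mathbb E\,S^{2j}\lesssim(4p)^{2j}\sqrt p\int_{\mathbb R}\xi^{2j}e^{-p\xi^2}d\xi.$$
So $\mathbb ES^{2j}$ is at most the $2j$-th moment of a centered Gaussian of variance $Cp$, for an absolute constant $C$. The odd moments of $S$ of order below $p$ vanish. Expanding the $p$-th power, $\mathbb E(\sum_{u\in A}S(\xi_u))^p$ is at most the $p$-th moment of a centered Gaussian of variance $Cp|A|$. Its $p$-th root is $O(p\sqrt{|A|})$. ∎

### A.2 Proof of Lemma 3.4

All three inequalities hold initially, provided $C_0\ge9$. Write $\varphi^*:=\varphi(\max\{\rho,\sigma\})$.

(a) We have $\varphi_{2\sigma}\le\varphi_\sigma\le4\varphi_{2\sigma}$ and $F_\sigma\le2F_{2\sigma}$. So (4) gives
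$$\partial_t(4\mu_{2\sigma}-\mu_\sigma)\ge-K\varphi_{2\sigma}\cdot(4\mu_{2\sigma}-\mu_\sigma),$$
and the difference stays nonnegative.

(b) Let $m:=\mu_\sigma(B(y,3\sigma))$, $M:=M(y,\sigma)$ and $g:=g(y,\sigma)$. Since $\nu(B(y,3\sigma))\le9M$, (4) and (5) give
$$\partial_tm\le144K\varphi^*M-69\varphi^*m+F_\sigma\mathbf 1_{\rho\le3\sigma}.$$
Suppose $\rho\le3\sigma$. A point $z\notin B(y,6\sigma)$ contributes at most $J(z)$ to $F_\sigma$, and at least $(\frac19-\frac1{36})J(z)=J(z)/12$ to $g$. By Lemma 3.1(b), the other points contribute at most $C\varphi^*M$ to $F_\sigma$, for an absolute constant $C$. So $F_\sigma\le12g+C\varphi^*M$.

Lemma 3.1(a) gives $\partial_tM\ge g-68\varphi^*M$. For $C_0:=144K+C$, we conclude that
$$\partial_t(m-C_0M)\le-69\varphi^*(m-C_0M).$$
So $m-C_0M$ stays nonpositive.

(c) Let $m:=\mu_\sigma(B(y,\sigma/2))$ and $T:=\sum_z\nu(z)(1-2d(y,z)/\sigma)^+$. Then $\frac12\nu(B(y,\sigma/4))\le T\le\nu(B(y,\sigma/2))$. By (4) and (5),
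$$\partial_tm\ge\tfrac K{16}\varphi^*T-16K\varphi^*m+F_\sigma\mathbf 1_{\rho\le\sigma/2},\qquad\partial_tT\le2F_\sigma\mathbf 1_{\rho\le\sigma/2}.$$
Hence $\partial_t(256m-T)\ge-16K\varphi^*(256m-T)$, and $256m\ge T$ at all times. ∎

### A.3 Proof of Corollary 1.4

Root the tree, and attach leaves by edges of length zero so that all requests are at leaves. Apply Theorem 1.1 with $k':=h+\lfloor(k-h)/2\rfloor$ servers. Its fraction of spare servers is at least $\varepsilon/3$.

Let $\lambda:=\varepsilon/2$, so that $(1+\lambda)k'\le k$. Let $X_u$ be $1+\lambda$ times the expected number of that algorithm's servers in the subtree of $u$. This is a deterministic function of the requests so far.

We keep an integer $N_u\in(X_u-1-\lambda,\,X_u]$, initially $\lfloor X_u\rfloor$, and change it by as little as possible in each step. A requested leaf has $X_u\ge1+\lambda$, and so $N_u\ge1$.

We claim that $N_u\ge\sum_cN_c$ always holds, where $c$ ranges over the children of $u$. There are three cases in each step.

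- If $N_u$ decreased, it now equals $\lfloor X_u\rfloor\ge\sum_c\lfloor X_c\rfloor\ge\sum_cN_c$.
- If some child $c$ increased, then $N_c\le X_c-\lambda$. So $\sum_cN_c\le X_u-\lambda<N_u+1$.
- Otherwise the inequality carries over from the previous step.

Thus the numbers $N_u$ are the subtree counts of a configuration of at most $k$ servers. Between two consecutive unit changes of $N_u$, the linearly interpolated value of $X_u$ moves by at least $\lambda$. So the cost is at most $(1+\lambda)/\lambda$ times the expected cost of the randomized algorithm, plus a constant. ∎
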